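\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\pd}{pardeg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}

\title[Components of parabolic $\Sp(2n,\R)$-Higgs moduli spaces]{Components of moduli spaces of parabolic $\Sp(2n,\R)$-Higgs bundles and Higgs $V$-bundles for every Toledo invariant}
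\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the connected components of the moduli spaces of parabolic $\Sp(2n,\R)$-Higgs bundles in positive genus, for every $n$, all real weights and every Toledo invariant. The Higgs field may be required to be strongly parabolic at any subset of the marked points, so the result covers Higgs $V$-bundles and representations of cocompact Fuchsian groups. The moduli space is non-empty exactly when the Toledo invariant lies in an explicit interval depending on the weights. It is connected in the interior of this interval, and we count its components at the endpoints. The same holds in genus zero for sufficiently spread out weights.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g$ with canonical bundle $K$, and let $D\subset X$ be a set of $s\ge1$ points with $2g-2+s>0$. A parabolic $\Sp(2n,\R)$-Higgs bundle on $(X,D)$ consists of a parabolic bundle $V$ of rank $n$ and symmetric parabolic maps $\beta:V^\vee\to V\otimes K(D)$ and $\gamma:V\to V^\vee\otimes K(D)$. Semistability bounds the Toledo invariant $\tau=\pd V$ by $n(g-1+\frac s2)$, and the objects attaining this bound are called maximal.

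Without parabolic structure, the components of the moduli space were counted by W. Goldman \cite{Gol} for $n=1$, and by P. Gothen \cite{Got} and O. Garc\'ia-Prada and I. Mundet i Riera \cite{GM} for $n=2$. The last three authors treated the maximal and the zero Toledo invariant for all $n$ in \cite{GGM}. In the parabolic setting, the case $n=1$ is the subject of \cite{NS,Mon}, the general theory is developed in \cite{BGM}, and the components of maximal representations with unconstrained boundary holonomy are found in \cite{St,AGRW}. The work closest to ours is that of G. Kydonakis, H. Sun and L. Zhao \cite{KSZ1,KSZ2}. They attach orthogonal $V$-bundles (orbifold bundles) to maximal objects with rational weights, and use Bott-Morse theory to give a component count in that case.

In this article we drop both maximality and rationality. Moreover, we declare each point of $D$ to be \emph{weak} or \emph{strong}. At a weak point $\beta$ and $\gamma$ are parabolic, as in the count of \cite{KSZ2}. At a strong point they are strongly parabolic, which is the condition satisfied by Higgs $V$-bundles. Fix weights $\alpha_1(x),\dots,\alpha_n(x)\in\R/\Z$ for $V$, repeated with multiplicity, and a number $\tau\in\sum_{x,i}\alpha_i(x)+\Z$. Denote by $\M(\alpha,\tau)$ the moduli space of polystable objects. Let $\rho_x\geq0$ be the least distance in $\R/\Z$ between two of the $2n$ entries of the list $\pm\alpha_i(x)$. Our standing hypothesis is
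\begin{equation}\tag{H}
g\ge1,\qquad\text{or}\qquad g=0\ \text{ and }\ \sum_{x\in D}\rho_x>2 .
\end{equation}

The answer is read off from a word attached to each $x\in D$. For small $\epsilon>0$, let $\tilde\alpha_i\in(-\frac12,\frac12)$ represent $\alpha_i(x)-\epsilon$ if $x$ is weak and $\alpha_i(x)+\epsilon$ if $x$ is strong. Put $\bar\alpha_i=\lim_{\epsilon\to0}\tilde\alpha_i$. Write down the signs of the $\tilde\alpha_i$ in order of increasing absolute value, and cancel adjacent pairs $+-$ as long as possible. There survive $a_x$ signs $-$, followed by $b_x$ signs $+$. Set
\[
\delta_x=b_x-2\sum_i\bar\alpha_i,\qquad
\tau^+(\alpha)=n\Big(g-1+\frac s2\Big)-\frac12\sum_{x\in D}\delta_x,\qquad
\tau^-(\alpha)=-\tau^+(-\alpha).
\]

\begin{thm*}{\bf\ref{thmA}}
Assume {\rm(H)}. The moduli space $\M(\alpha,\tau)$ is non-empty if and only if $\tau^-\le\tau\le\tau^+$. It is connected if $\tau^-<\tau<\tau^+$ or $\tau=0$.
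\end{thm*}

One always has $\tau^-\le0\le\tau^+$. Exchanging $V$ and $V^\vee$, we are left with the case $\tau=\tau^+>0$, in which the objects are in general not maximal. For $n=1$ there are then $2^{2g}$ components.

For $n\ge2$, call $x$ \emph{mixed} if $a_xb_x>0$, and \emph{balanced} if $a_x=b_x=0$. Let $q$ be the number of balanced points and $q'=\max(q-1,0)$. Put $\eta=1$ if there is a mixed point, or if $q=0$ and the number of points with $a_x>0$ is odd. Put $\eta=2$ otherwise. Call the data \emph{exceptional} if $g=1$, all points are strong, and there are $r\in\{1,2\}$ and $t_x\in\{0,\frac12\}$ with $r\sum t_x\in\Z$, such that at every $x$ at least $r$ surviving signs come from weights equal to $t_x$. Finally, $\langle t\rangle_x$ denotes the representative of $t$ modulo $\Z$ in $[0,1)$ if $x$ is weak, and in $(0,1]$ if $x$ is strong.

Suppose that $n=2$ and that no point is mixed. At a balanced point, label the two weights $w_x,w'_x$ in either order. At any other point, let $w_x=w'_x$ be the weight with the larger $\tilde\alpha_i$. Let $j_x$ be the number of entries of $(w_x,w_x')$ lying in $\frac12\Z$, and put
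\[
R=8g-8+2s+q+\sum_{x\text{ weak}}j_x-\sum_{x\text{ strong}}j_x .
\]
For $e\in\Z$, let $p_e$ be the number of labellings, out of $2^q$, such that
\begin{equation}\label{parity}
e\equiv s+\sum_{x\in D}\big(2w_x-\langle2w_x\rangle_x\big)\pmod2 .
\end{equation}

\begin{thm*}{\bf\ref{thmB}}
Assume {\rm(H)}, $n=2$ and $\tau=\tau^+>0$. If there is a mixed point, then $\M(\alpha,\tau)$ has $2^{2g+q'}$ connected components. Otherwise it has
\[
(2^{2g}-1)2^{q'}\eta+2^{2g}p_0+\Big\lceil\frac12\sum_{e=1}^{R-1}p_e\Big\rceil
\]
connected components, or six fewer if the data are exceptional.
\end{thm*}

For $n\ge3$ and $c\in\{0,1\}$, consider real sequences $\lambda_1\le\dots\le\lambda_{2n}$, strictly increasing if $x$ is strong, such that $\lambda_i+\lambda_{2n+1-i}=c$ and such that $\lambda_1,\lambda_3,\dots,\lambda_{2n-1}$ represent the weights at $x$ in some order. Put $I_i=(\lambda_i,\lambda_{i+1}]$ if $x$ is weak and $I_i=(\lambda_i,\lambda_{i+1})$ if $x$ is strong. Let $h^c_x$ be the number of these sequences which satisfy
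\begin{equation}\tag{A}
I_i\cap(\lambda_p+\Z)=\emptyset\qquad\text{whenever } p<i\le2n-p\ \text{ and }\ i\equiv p \pmod 2 .
\end{equation}
Such a sequence is determined by the order in which the weights appear. We show that $h_x^c\le1$ at a weak point, and also at a strong point with generic weights.

\begin{thm*}{\bf\ref{thmC}}
Assume {\rm(H)}, $n\ge3$ and $\tau=\tau^+>0$. Then $\M(\alpha,\tau)$ has
\[
2^{2g+q'}\eta+2^{2g-1}\Big(\prod_{x\in D}(h^1_x+h_x^0)+\prod_{x\in D}(h^1_x-h_x^0)\Big)
\]
connected components, where the first summand is replaced by $1$ if the data are exceptional.
\end{thm*}

These theorems give all the components of $\Hom(\Gamma,\Sp(2n,\R))$ for a cocompact Fuchsian group $\Gamma$ of positive genus (Corollary \ref{fuchs}). In the maximal case they do not agree with the totals stated in \cite{KSZ2}; see Remark \ref{compare}. We do not settle genus zero without (H), where Theorem \ref{thmA} is false as stated (Remark \ref{zero}).

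The strategy of locating minima goes back to N. Hitchin \cite{Hit}. The criterion that a complex of sheaves be an isomorphism is modelled on \cite{BGG}, and the reduction to quadric bundles on \cite{GGM}; rank two quadric bundles are studied in \cite{GO}. Orthogonal $V$-bundles are used as in \cite{KSZ1,KSZ2}, and the cancellation of signs is the bracketing rule familiar from crystal bases. The second summand in Theorem \ref{thmC} counts components which generalize the Hitchin components of \cite{Hit,BAG,ALS}.

\section{Parabolic $\Sp(2n,\R)$-Higgs Bundles and Their Weights}

This section fixes notation and bounds the Toledo invariant. We assume (H) throughout. Note that (H) is inherited by the weights of subbundles and quotients of $V$.

\subsection{Parabolic bundles}
We describe a parabolic bundle $P$ by valuations. Near $x\in D$, with local coordinate $z$, there are an \emph{adapted} meromorphic frame $e_i$ and real numbers $\nu_x(e_i)$ such that
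\[
\nu_x\Big(\sum f_ie_i\Big)=\min_i\big(\ord f_i+\nu_x(e_i)\big).
\]
The weights are the $\nu_x(e_i)$ modulo $\Z$. For $x\notin D$, let $\nu_x$ be the order of vanishing. As a sheaf, $P$ consists of the sections with all $\nu_x\ge0$. Duals, tensor products, subbundles and quotients inherit valuations, and $\pd P=\sum_{x\in X}\nu_x(\sigma)$ for any non-zero meromorphic section $\sigma$ of $\det P$.

Put $L=K(D)$, with $\nu_x(dz/z)=0$. Let $P_L\subset P\otimes L$ be the sheaf of sections with $\nu_x>0$ at the strong points. Serre duality gives $H^1(P_L)^*\subset H^0(P^\vee)$. We write $\{t\}\in[0,1)$ for the fractional part of $t$.

\begin{lem}\label{RR}
Let $P\ne0$ be a parabolic bundle, each weight of which at $x$ is the difference of two separate entries of the list $\pm\alpha_i(x)$. Then $\chi(P)\le\pd P\le\chi(P_L)$, and the inequalities are strict if $g\neq1$.
\end{lem}

\begin{proof}
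Summing over all $x\in D$ and all weights $w$ at $x$, Riemann-Roch gives
\[
\chi(P)=\pd P-(g-1)\rk P-\sum\{w\},\qquad \chi(P_L)=\pd P+(g-1)\rk P+\sum(1-\langle w\rangle_x).
\]
Both $\{w\}$ and $1-\langle w\rangle_x$ are at least $\rho_x$.
\end{proof}

\subsection{The moduli space}
Our objects are triples $(V,\beta,\gamma)$ with $\beta\in H^0((S^2V)_L)$ and $\gamma\in H^0((S^2V^\vee)_L)$. A triple defines the symplectic Higgs bundle
\[
E=V\oplus V^\vee,\qquad\Phi=\begin{pmatrix}0&\beta\\ \gamma&0\end{pmatrix},
\]
which is $\Z_2$-graded with $V$ even and $V^\vee$ odd. As in \cite{KSZ2}, the triple is called semistable or polystable when $(E,\Phi)$ is. We use C. Simpson's theorem \cite{Si1} that tensor products of polystable parabolic Higgs bundles are polystable. By Jordan-H\"older filtrations, the same holds for semistable ones.

The stack of semistable triples is affine over the stack of semistable parabolic Higgs bundles of rank $2n$, since one only adds an involution and a symplectic form subject to closed conditions. Hence it has a good moduli space $\M=\M(\alpha,\tau)$ \cite[Lemma 4.14]{Al}, affine over the quasi-projective moduli space of \cite{Yo}. (Real weights can be replaced by nearby rational ones satisfying the same relevant linear equalities and inequalities.) The points of $\M$ are the polystable triples, and $\M$ has the same connected components as the stack.

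\subsection{The bound on the Toledo invariant}\label{cuts}
Fix $x\in D$ and number the weights so that $|\tilde\alpha_1|\le\dots\le|\tilde\alpha_n|$. The sum of the first $j$ signs has least value $-a_x$, and a \emph{cut} is an index $0\le j\le n$ where this value is attained. No cancelled pair and no two equal weights are separated by a cut. The surviving signs $-$ lie before it and the surviving signs $+$ after it.

Given a cut, take an adapted frame of $V$ with $\nu_x(e_i)=\bar\alpha_i+1$ if $i>j$ and $\tilde\alpha_i<0$, and $\nu_x(e_i)=\bar\alpha_i$ otherwise. These numbers lie in an interval of length less than $1$, and the last $n-j$ are the largest. Thus the lattice $V'$ spanned by the $e_i$ is canonical.

\begin{lem}\label{delta}
The number $\delta_x$ is the least value of $\nu_x(\det\gamma)$ over the germs $\gamma$ of $(S^2V^\vee)_L$ at $x$.
\end{lem}

\begin{proof}
Write $\gamma(e_i,e_l)=\gamma_{il}\,dz/z$. The condition on $\gamma$ is that $\ord\gamma_{il}$ exceed $\nu_x(e_i)+\nu_x(e_l)$, computed with $\tilde\alpha$ in place of $\bar\alpha$. This sum lies in $(-1,1)$ if $i,l\le j$, in $(0,1)$ if $i\le j<l$, and in $(0,2)$ if $i,l>j$. So the matrix is holomorphic and its last $n-j$ rows are divisible by $z$. Therefore
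\[
\nu_x(\det\gamma)\ge n-j-2\sum_i\nu_x(e_i)=\delta_x .
\]
Equality holds if and only if the two forms
\begin{equation}\label{blocks}
\big(\gamma_{il}(0)\big)_{i,l\le j}\qquad\text{and}\qquad\big((\gamma_{il}/z)(0)\big)_{i,l>j}
\end{equation}
are non-degenerate. This is achieved by pairing the two members of each cancelled pair with each other, and each survivor with itself.
\end{proof}

Put $m=2(\tau^+-\tau)$. It is an integer congruent to $\sum a_x$ modulo $2$. If $\det\gamma\ne0$, then
\begin{equation}\label{zeros}
m=\sum_{x\notin D}\nu_x(\det\gamma)+\sum_{x\in D}\big(\nu_x(\det\gamma)-\delta_x\big)\ge0 .
\end{equation}

\begin{lem}\label{MW}
\begin{enumerate}
\item We have $\tau^+\ge0$. Equality holds if and only if $g=1$, all points are strong, and at each point the weights are all $0$ or all $\frac12$.
\item A semistable triple has $\tau\le\tau^+$. If $\tau=\tau^+$ and $\det\gamma=0$, then $\pd\ker\gamma=0$ and the data are exceptional.
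\end{enumerate}
\end{lem}

\begin{proof}
(1) Diagonal germs give $\delta_x\le\sum_i\langle-2\alpha_i\rangle_x\le n(1-\rho_x)$. So $\tau^+\geq0$, with equality exactly when $g=1$ and every $\delta_x=n$. Using also germs with one hyperbolic block, we see that $\delta_x=n$ means $\langle-\alpha_i-\alpha_l\rangle_x=1$ for all $i,l$.

(2) Let $N=\ker\gamma$. It is $\Phi$-invariant, so $\pd N\le0$. By Lemma \ref{delta}, $\delta_x$ is subadditive in the weights. With \eqref{zeros} and (1) this gives
\[
\tau\le\pd(V/N)\le\tau^+(V/N)\le\tau^+(V/N)+\tau^+(N)\le\tau^+(V).
\]
Suppose that $N\neq0$ and that equality holds throughout. Then $g=1$, all points are strong, $N$ has a single weight $t_x\in\{0,\frac12\}$ at each $x$, and $\rk N\cdot\sum t_x\in\Z$. Moreover $\delta_x(V)=\delta_x(V/N)+\rk N$. At a strong point the weights $0$ give signs $+$ at the start of the word, and the weights $\frac12$ give signs $-$ at its end. Deleting the outermost such sign lowers $\delta_x$ by $1$ if it survives, and by $0$ otherwise. Hence the data are exceptional.
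\end{proof}

\section{Bott-Morse Theory on $\M(\alpha,\tau)$}

The group $\C^*$ acts on $\M$ by scaling $\Phi$. In this section we find, in every connected component, a fixed point of one of two simple kinds. We argue algebraically, so that singular points and weak points are both covered.

\subsection{Limits and minima}
The next proof is a variant of the iteration in \cite{Si3}.

\begin{lem}
For every $y\in\M$ the limit $\lim_{t\to0}t\cdot y$ exists.
\end{lem}

\begin{proof}
Consider increasing real filtrations of $V$ by subbundles, extended to $E$ by duality, such that $\Phi(E_{\le t})\subset E_{\le t+1}\otimes L$. Such a filtration is given by a full flag $(V_i)$ and numbers $t_1\le\dots\le t_n$. Define its degree to be
\[
\frac12\int\pd E_{\le t}\,dt=-t_n\tau+\sum_{i<n}(t_{i+1}-t_i)\pd V_i .
\]
For a fixed flag, the allowed $(t_i)$ form one of finitely many rational polyhedra. The degree is linear, and by semistability it is non-positive on the recession cone. It therefore attains its maximum along a face. Choose a rational point on each face of each polyhedron. As the flag varies, the degrees at these finitely many points form a closed discrete set which is bounded above. So some rational filtration has the greatest possible degree.

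Its associated graded triple, with the part of $\Phi$ of degree one, is semistable. Otherwise, refining the filtration by a small multiple of the Harder-Narasimhan filtration of the graded object would increase the degree. The Rees construction exhibits this graded triple as the limit.
\end{proof}

The action lifts to the polarization of $\M$, which is built from determinant line bundles of the underlying parabolic bundle. The weight of this lift is a locally constant function $f$ on the fixed locus, which replaces $\|\Phi\|^2$. We choose its sign so that $f(\lim_{t\to0}ty)<f(\lim_{t\to\infty}ty)$ for every non-constant orbit having both limits. A \emph{minimum} is a fixed point at which $f$ is least among the fixed points in the same connected component of $\M$. Every component contains a minimum.

\subsection{The deformation complex}
A polystable $E$ is a sum of stable $\Z_2$-graded Higgs bundles of degree zero. On each of them the symplectic form is either non-degenerate or zero. So $E$ is an orthogonal sum of \emph{blocks}, each of which is either stable, or \emph{hyperbolic}, that is, of the form $F\oplus F^\vee$ with $F$ stable.

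At a fixed point, each stable summand is fixed by $\C^*$. It is therefore a chain $F_1\to\dots\to F_\ell$ with non-zero maps and alternating parities \cite[Lemma 4.1]{Si2}. We call $\ell$ the length of $F$ and of its block, and we place $F_i$ in degree $i-\frac{\ell+1}2$. This grading of $E$ is compatible with duality and with isomorphisms between summands.

Deformations of a triple $\xi$ are governed by the complex
\[
C:\ \End V\xrightarrow{\ \ad\Phi\ }(S^2V\oplus S^2V^\vee)_L .
\]
For stable summands $F,F'$ we also have $C(F,F'):\Hom^{\rm even}(F,F')\to\Hom^{\rm odd}(F,F')_L$. This is a direct summand of $C$ if $F$ and $F'$ lie in different blocks, or if $F=F'$ lies in a hyperbolic block. The \emph{part of degree $k$} of such a complex has its source in degree $k$ and its target in degree $k+1$.

We use the standard Kuranishi model (see \cite{AHR} for the slice theorem behind it). Near a polystable $\xi$, the space $\M$ is isomorphic to $\kappa^{-1}(0)/\!\!/\Aut(\xi)$, where $\kappa:\HH^1(C)\to\HH^2(C)$ is a germ without constant or linear term. The model is equivariant for $\Aut(\xi)$ and for gradings, and $t\in\C^*$ acts on the part of degree $k$ by $t^{-k}$.

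\begin{lem}\label{crit}
Let $\xi'$ be a sum of some of the blocks of a minimum, with any rational grading for which $\Phi$ has degree one. Suppose that the Kuranishi map of $\xi'$ vanishes on a graded subspace of $\HH^1$ with positive degrees. Then every vector in this subspace has $0$ in the closure of its $\Aut(\xi')$-orbit.
\end{lem}

\begin{proof}
Otherwise we get a polystable $y\not\cong\xi'$ with $\lim_{t\to\infty}ty=\xi'$. A triple is determined by its $\Z_2$-graded Higgs bundle, because two compatible symplectic forms differ by a self-adjoint automorphism, which has a self-adjoint square root. By Krull-Schmidt, the orbit therefore remains non-constant after adding the other blocks. Its limit at $0$ has smaller $f$ than the minimum, which is absurd.
\end{proof}

\begin{lem}\label{iso}
At a fixed point, $\HH^2(C)$ is concentrated in degree $-1$. For $k>0$, the part of degree $k$ of $C$ or of $C(F,F')$ has $\HH^1=0$ if and only if its differential is an isomorphism of sheaves.
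\end{lem}

\begin{proof}
By Serre duality, $\HH^2(C)^*$ consists of odd endomorphisms of $(E,\Phi)$. These are built from isomorphisms between stable summands, so they have degree zero. This gives the first assertion.

We claim that for $k\neq0$, a non-zero subbundle $U\subset\End(E)_k$ killed by $\ad\Phi$ has $\pd U<0$. Since $\End E$ is semistable, the alternative is that $U$ is semistable of degree zero. Choose $F,F'$ such that $U\to\Hom(F,F')$ is non-zero. The Higgs bundles $U\otimes F$ and $U^\vee\otimes F'$ are semistable of degree zero. By stability of $F$ and $F'$, the map $U\otimes F\to F'$ is generically surjective and $F\to U^\vee\otimes F'$ is injective. So the degrees occurring in $F'$ are those occurring in $F$, shifted by $k$. Both sets are symmetric about $0$, which forces $k=0$ and proves the claim.

Now let $k>0$. The kernel $U$ of the differential is as in the claim. The cokernel modulo torsion is $P_L$, where $P^\vee\subset\End(E)_{-k-1}$ is also as in the claim. By Lemma \ref{RR}, $\chi(U)<0$ if $U\ne0$, and $\chi(P_L)>0$ if $P\ne0$. Hence $\dim\HH^1\ge\chi(\mathrm{coker})-\chi(U)$ is positive unless kernel and cokernel both vanish.
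\end{proof}

In particular, $\kappa$ vanishes on the part of $\HH^1(C)$ of positive degree.

\subsection{Classification of the minima}
For $n\ge2$, a \emph{principal chain} is a triple for which $E$ is a self-dual chain $E_1\to\dots\to E_{2n}$ of parabolic line bundles with non-zero maps, and $V=\bigoplus_{i\text{ odd}}E_i$. It is \emph{admissible} if the differential of $C$ is an isomorphism in every positive degree.

\begin{prop}\label{minima}
Up to exchanging $V$ and $V^\vee$, a minimum either has $\beta=0$ or is a stable admissible principal chain.
\end{prop}

\begin{proof}
Twisting $F$ in a hyperbolic block by a line bundle of degree zero moves us within a connected part of the fixed locus, so it gives another minimum. We may thus assume that the stable summands in hyperbolic blocks occur only once in $E$. For $g=0$ this is automatic, since $E$ has distinct weights at some point.

Let $F,F'$ be stable summands of even lengths $\ell,\ell'$. We first show:
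\begin{quote}
$(*)$ $C(F,F')$ has non-zero $\HH^1$ in some positive degree, unless $\ell=\ell'=2$ and $F_1,F'_1$ have the same parity.
\end{quote}
The top degree of $\Hom(F,F')$ is $k=\frac{\ell+\ell'}2-1>0$. If the parities differ, then $\Hom(F_1,F'_{\ell'})$ is even and is killed by $\ad\Phi$. If they agree, take a general local section $\psi$ of $\Hom(F_2,F'_{\ell'-1})$. Then $\psi\Phi+\Phi\psi$ is non-zero, even, of degree $k-1$, and commutes with $\Phi$. So $(*)$ follows from Lemma \ref{iso}.

\emph{Step 1. Hyperbolic blocks have length at most $2$.} If $\ell\ge3$, then $C(F,F)$ has a class of positive degree. For even $\ell$ this is $(*)$, and for odd $\ell$ it holds because $\Hom(F_1,F_\ell)$ is even and killed by $\ad\Phi$. The automorphism group $\C^*$ of the block fixes this class, contradicting Lemma \ref{crit}.

\emph{Step 2. Two different blocks of even length both have length $2$ and start with the same parity.} Note that for even length $F$ and $F^\vee$ start with the same parity. If the assertion fails, use $(*)$ to choose a non-zero class of positive degree for each stable summand $F$ of the first block and $F'$ of the second. Let $v$ be the sum of these classes. The identity component of the automorphism group of the two blocks is a torus, and the set of weights of $v$ is symmetric about $0$. This is clear if the torus consists of the scalars of the hyperbolic blocks. The only other case is that of two isomorphic stable blocks, where $\mathrm{diag}(1,-1)\in\mathrm O(2,\C)$ inverts the torus and sends $v$ to $-v$. So $0$ is not in the orbit closure of $v$, a contradiction.

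\emph{Step 3. A block $E'$ of length $2r\ge4$ is the only block.} Stable blocks have even length, since the symplectic form is odd. It thus remains to exclude a second block $F\oplus F^\vee$ of length one. We may assume that $E'_1$ and $F$ lie in $V$. The sheaf $\Hom(E'_1,F)$ is killed by $\ad\Phi$, so there is a class $u\ne0$ of degree $r-\frac12$ for $C(E',F)$. Furthermore,
\begin{equation}\label{section}
H^0\big((S^2F^\vee)_L\big)\ne0\quad\text{after a suitable twist of }F.
\end{equation}
Indeed, by Lemma \ref{RR} this sheaf either has $\chi>0$, or has degree zero on an elliptic curve, in which case a twist by some line bundle of degree zero has a section \cite{At}. A non-zero section is a class $v$ of degree $-1$.

The scalars on $F$ act with weight $1$ on $u$, weight $-2$ on $v$, and weights at least $-2$ on $\HH^2$. The quantity $\text{degree}-\frac12\text{weight}$ is therefore positive on $u$, zero on $v$ and non-positive on $\HH^2$. So on the plane spanned by $u$ and $v$, the map $\kappa$ depends only on the coordinate of $v$. Its terms would then have weight at most $-4$, so it vanishes on the plane. Now regrade, placing $F$ in degree $-1$ and $F^\vee$ in degree $1$. Then $u$ and $v$ have degrees $r-\frac32$ and $1$, and the orbit of $u+v$ is closed. This contradicts Lemma \ref{crit}.

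\emph{Step 4.} If all blocks have length at most $2$, then $\beta=0$ or $\gamma=0$ by Step 2. Otherwise $E$ is a stable chain $E_1\to\dots\to E_{2r}$ with $r\ge2$, and the triple has automorphism group $\{\pm1\}$. By Lemmas \ref{crit} and \ref{iso}, the differential of $C$ is an isomorphism in positive degrees. We must show that the $E_i$ are line bundles.

Work over the function field of $X$, identify $\mathfrak{sp}(E)$ with $S^2E$, and put $S_c=\sum_{i+j=c}E_iE_j$. Dualizing, we find that $\Phi:S_{c-1}\to S_c$ is bijective for $c=3,5,\dots,2r-1$. For $c=3$ this is the map $S^2E_1\to E_1\otimes E_2$. So $\Phi$ is injective on $E_1$, and $\rk E_1=\rk E_2=1$.

Decompose $E$ into graded Jordan strings. The set of strings is symmetric under $i\mapsto2r+1-i$. One string starts at $1$, it has length at least two, and no string starts at $2$ or at $2r$. Suppose that another string starts at $a$. Its product with the first string is a direct summand of $S^2E$, whose lowest part has dimension one and lies in $S_{a+1}$. So $a$ is odd. No string has length one, since it or its mirror image would start at an even place. The product therefore has dimension two in $S_{a+2}$, which forces $a=2r-1$. The strings are then $[1,2]$ and $[2r-1,2r]$, so $r=2$ and the middle map vanishes. This is impossible, so there is only one string.
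\end{proof}

\subsection{Admissible chains}
Consider a principal chain and a point $x\in D$. Choose local meromorphic frames $f_i$ of $E_i$ with $\Phi f_i=f_{i+1}\,dz/z$. Put $\lambda_i=\nu_x(f_i)$ and $\theta_i=\lambda_{i+1}-\lambda_i=\theta_{2n-i}$. The sum $\lambda_i+\lambda_{2n+1-i}$ is an integer $c_x$, namely the order of the symplectic product of $f_n$ and $f_{n+1}$. We normalize so that $c_x\in\{0,1\}$. For $x\notin D$ we do the same with $dz$ in place of $dz/z$, and treat $x$ as weak. Put $d_i=\pd E_i$.

\begin{lem}\label{adm}
A principal chain is admissible if and only if {\rm(A)} holds at every $x\in X$. In that case $\tau=\tau^+$, and if the chain is stable then $\tau^+>0$.
\end{lem}

\begin{proof}
In degree $k>0$ the source of $C$ is spanned by the $f_if_j$ with $i<j$ and $i+j=2n+1+k$, where $k$ is even. The differential sends $f_if_j$ to $(f_{i+1}f_j+f_if_{j+1})\,dz/z$. Indexing both bases by $j$, we get a triangular matrix. Its diagonal entries, computed in generators of the two sheaves, are units if and only if
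\begin{equation}\label{unit}
\{\lambda_i-\lambda_p\}+\theta_i=\langle\lambda_{i+1}-\lambda_p\rangle_x,\qquad p=2n+1-j .
\end{equation}
This is (A).

Taking $p=1$ and using $\theta_1=\theta_{2n-1}$, we see that \eqref{unit} holds for $p=1$ and all odd $i$. Off $D$ this gives $\theta_i=0$ for odd $i$, so $\det\gamma$ has no zeros there. At $x\in D$, take any germ of $(S^2V^\vee)_L$. Its entry from $E_i\subset V$ to $E_j\subset V^\vee$ has valuation at least
\[
\langle\lambda_j-\lambda_i\rangle_x\ge\langle\lambda_j-\lambda_1\rangle_x-\{\lambda_i-\lambda_1\}.
\]
Its determinant therefore has valuation at least $\sum_{i\text{ odd}}\theta_i=\nu_x(\det\gamma)$. So $\nu_x(\det\gamma)=\delta_x$, and $m=0$ by \eqref{zeros}.

Finally,
\begin{equation}\label{degs}
d_i-d_{i+1}=2g-2+s-\sum_{x\in X}\theta_i(x).
\end{equation}
If $\tau^+=0$, then Lemma \ref{MW} gives $g=1$ and $\theta_i\ge1$ on $D$. Hence $d_1\le\dots\le d_{2n}=-d_1$, and the chain is not stable.
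\end{proof}

\begin{prop}\label{own}
A principal chain is stable if and only if $d_1+\dots+d_j>0$ for $0<j<2n$. Different connected components of the set of stable admissible chains lie in different connected components of $\M$, and these contain no point with $\beta=0$.
\end{prop}

\begin{proof}
The inequalities are clearly necessary. Suppose that $(E,\Phi)$ has a full flag $(N_j)$ with
\begin{equation}\label{hess}
\Phi(N_j)\subset N_{j+1}\otimes L\quad\text{and}\quad\pd N_j>0\qquad(0<j<2n),
\end{equation}
and that no $N_j$ is invariant. A non-zero local section of $N_{2n-r}$ generates under $\Phi$ a subsheaf of rank greater than $r$. So a proper invariant subbundle of rank $r>0$ injects into $E/N_{2n-r}$, and has negative degree. Thus $(E,\Phi)$ is stable, which proves the first assertion.

Let $\mathcal H$ be the locus of semistable triples having a flag as in \eqref{hess}. It is closed, because subbundles of positive degree form bounded families and parabolic degrees do not drop on taking saturated limits. On $\mathcal H$ no $N_j$ can be invariant. So $(E,\Phi)$ is stable, $\M$ is smooth along $\mathcal H$, and $\Phi^{2n-1}\ne0$. In particular $\beta\neq0$.

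Let $\xi$ lie in a component $Y$ of the set of stable admissible chains. Deformations of $\xi$ together with the flag $N_j=E_1\oplus\dots\oplus E_j$ are governed by the part of $C$ of degree at most $0$. This part has the same hypercohomology as $C$. Hence every point near $\xi$ lies in $\mathcal H$ and has its limit at $0$ in $Y$. The irreducible component of $\M$ through $\xi$ is therefore contained in $\mathcal H$. By smoothness it is a connected component. Its general point has limit in $Y$, so it determines $Y$.
\end{proof}

\begin{cor}\label{reduce}
Let $\tau\ge0$. The components of $\M$ containing no point with $\beta=0$ correspond bijectively to the components of the set of stable admissible chains. There are none unless $\tau=\tau^+>0$.
\end{cor}

\begin{proof}
A polystable triple with $\gamma=0\ne\beta$ has $\tau<0$. By Lemma \ref{adm}, so does a stable admissible chain with $V$ and $V^\vee$ exchanged. Now apply Propositions \ref{minima} and \ref{own}.
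\end{proof}

\section{Parabolic Quadric Bundles vs. Orthogonal $V$-Bundles}

A \emph{quadric bundle} is a pair $(V,\gamma)$, regarded as a triple with $\beta=0$. Let $\Q$ be the stack of all quadric bundles, semistable or not, with weights $\alpha$, degree $\tau$ and $\det\gamma\ne0$. It is smooth, because its deformation complex
\begin{equation}\label{pair}
\End V\longrightarrow(S^2V^\vee)_L
\end{equation}
has torsion cokernel. In this section we find the components of $\Q$ and decide which of them contain semistable points.

\subsection{The correspondence}
Let $\Q^\circ\subset\Q$ be the open substack where $\nu_x(\det\gamma)=\delta_x$ for all $x\in D$, and where the other zeros of $\det\gamma$ are simple. They form a set $Z\subset X\setminus D$ of $m$ points.

Any small deformation $\gamma_t$ of $\gamma$ over a disc, with $\det\gamma\neq0$ on the boundary, extends to a deformation of $(V,\gamma)$: reglue $V$ along the boundary by $(\gamma^{-1}\gamma_t)^{1/2}$. It follows that $\Q^\circ$ is dense in $\Q$, and that the points of $Z$ can be moved freely.

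At $x\in D$ choose the cut $j=0$ if $a_x=0$, the cut $j=n$ if $b_x=0<a_x$, and any cut if $x$ is mixed. Take the lattice $V'$ and the frame of \S\ref{cuts}. Give $X$ cone points of order two along $D\cup Z$, with local charts $z=\zeta^2$. At $x\in D$ replace $e_i$ by $\zeta e_i$ for $i\le j$. At a point of $Z$ divide a vector spanning the radical of $\gamma$ by $\zeta$. Finally, tensor with a fixed $K^{-1/2}$. By \eqref{blocks}, the result is a $V$-bundle $W$ with a non-degenerate symmetric form. Its isotropy is a reflection at the points of $Z$, and $\mathrm{diag}(-1_j,1_{n-j})$ at $x\in D$. This construction can be reversed to give $(V',\gamma)$.

To recover $V$ from $V'$, one needs a flag in each eigenspace of $W_x$. In the first eigenspace the steps are $F^t=\langle e_i:i\le j,\ \tilde\alpha_i\ge t\rangle$, and the only condition is $F^t\perp F^{t'}$ for $t+t'>0$. One can choose first the isotropic steps, with $t>0$, and then the others in order of increasing dimension, each between its predecessor and the orthogonal of an isotropic step. So the flags form a tower of Grassmann bundles over the variety of isotropic subspaces of dimension $(j-a_x)/2$ in $\C^j$. This tower is non-empty by Lemma \ref{delta}. The second eigenspace is treated in the same way, with isotropic subspaces of dimension $(n-j-b_x)/2$ in $\C^{n-j}$.

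With our choice of cuts, these varieties are connected unless $x$ is balanced. At a balanced point there are two components, indexed by the orientations of $W_x$. The holomorphic structures on a smooth orthogonal $V$-bundle form an affine space. Thus, for fixed $Z$, the components of the stack of our quadric bundles correspond to the isomorphism classes of real $\mathrm O(n)$ $V$-bundles $W$ with the above isotropy, oriented at the balanced points.

\subsection{Topological invariants}
The first invariant is the real line $V$-bundle $\Delta=\det W$, together with its orientations at the balanced points. Since $m+\sum a_x$ is even, such \emph{determinant data} exist. They form a torsor under $H^1(X,D_b;\Z_2)$, where $D_b$ is the set of balanced points. This group has order $2^{2g+q'}$. We call a component of $\Q$ \emph{split} if $n=2$, $m=0$ and $\Delta$ is trivial.

\begin{prop}\label{top}
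If $m>0$, then $\Q$ is non-empty and irreducible. If $m=0$, then over each determinant datum there is one component when $n=1$, and there are $\eta$ components when $n\geq2$, apart from the split case.
\end{prop}

\begin{proof}
Fix $Z$ and a determinant datum. For $n=1$ this determines $W$, so let $n\geq2$. We classify pairs consisting of $W$ and an identification $\det W\cong\Delta$. Such pairs exist because $\mathrm{SO}(n)$ is connected. Given two of them, choose isomorphisms near the cone points. The only obstruction to extending these lies in $H^2(X;\pi_1\mathrm{SO}(n))$, taken relative to the chosen neighbourhoods and with coefficients twisted by $\Delta$. Outside the split case this group is $\Z_2$.

Suppose that the isotropy at some point has both eigenvalues. Change the local isomorphism there by $-1$ on a plane meeting both eigenspaces. Over the boundary circle this plane is the sum of a trivial line and a M\"obius band, and on it $-1$ is homotopic to a full twist. So the obstruction changes, and there is a single class.

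This applies whenever $m>0$. As $Z$ varies, the determinant data form a covering of the configuration space of $m$ points in $X\setminus D$. Moving a point of $Z$ along a loop adds the Poincar\'e dual of the loop, and $H_1(X\setminus D;\Z_2)\to H^1(X,D_b;\Z_2)$ is surjective. So the covering is connected. The map from $\Q^\circ$ to it is open and surjective with connected fibres. Hence $\Q$ is connected, and irreducible since it is smooth.

It remains to treat $m=0$ with no mixed point. The isotropy is then $\pm1$ everywhere, so the local isomorphisms form a connected set and there are exactly two classes of pairs. If $q>0$, the orientations fix the identification with $\Delta$, and we are done. If $q=0$, we must decide whether reversing the identification exchanges the two classes.

If the isotropy is $-1$ at an even number of points, a twist by a line $V$-bundle makes $W$ an ordinary bundle, and $w_2$ separates the classes. If this number is odd, then $n$ is even, and we can write $W=W_2\oplus W'$ with $\rk W_2=2$ and $\det W_2=\Delta$. When $\Delta$ is trivial, the reversal changes the sign of the Euler number of $W_2$, which lies in $\frac12+\Z$, so it exchanges the classes. When $\Delta$ is non-trivial, it exchanges them unless $W_2$ has an automorphism of determinant $-1$. Such an automorphism would split off a real line $V$-bundle with non-trivial isotropy at an odd number of points, and there is no such line $V$-bundle.
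\end{proof}

\subsection{Semistability}

\begin{prop}\label{raise}
Every semistable quadric bundle can be joined, through semistable quadric bundles, to one with $\det\gamma\ne0$.
\end{prop}

\begin{proof}
In the given connected family, choose $(V,\gamma)$ with $\gamma$ of greatest generic rank. Subbundles of $\ker\gamma$ have degree at most zero; let $N_0$ be the largest one of degree zero. Then $(V,\gamma)$ degenerates to the semistable sum of $(V/N_0,\gamma)$ and of quadric bundles $(F,0)$, with $F$ stable of degree zero. Any quadratic form on such an $F$ is semistable. So if some $F$ occurred, \eqref{section} would allow us to increase the rank. Hence $N_0=0$.

Suppose that $N=\ker\gamma\ne0$. All its non-zero subbundles have negative degree, so there is no non-zero map $N^\vee\to N$. The cokernel of \eqref{pair} modulo torsion is $(S^2N^\vee)_L$. It has $H^1=0$ by Serre duality, and $H^0\ne0$ by Lemma \ref{RR}. So the deformations of $(V,\gamma)$ are unobstructed, and one of them has derivative non-zero on $N$. It increases the rank, a contradiction.
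\end{proof}

\begin{prop}\label{exist}
Let $\tau\ge0$. A component of $\Q$ contains no semistable point if and only if it is split and its general member has an isotropic line subbundle $N$ with $\pd N>\tau/2$.
\end{prop}

\begin{proof}
Such an $N$ gives the destabilizing subbundle $N\oplus(V/N)^\vee$, and semistability is open.

Conversely, suppose that all members are unstable. The Harder-Narasimhan filtration of $(E,\Phi)$ is $\Z_2$-graded and self-dual, so it comes from a flag in $V$. Let $A\subset\End V$ be the sheaf preserving this flag, and let $B\subset(S^2V^\vee)_L$ be the saturation of the image of $A$. Let $C'$ be the subcomplex $A\to B$ of \eqref{pair}, and let $C''$ be the quotient.

Over a dense open part of the component the flag varies in a family with constant weights. The stabilizer of a flag has finitely many orbits on symmetric forms, so we may also assume that the orbit of $\gamma$ at a general point of $X$ is constant. The derivative of $\gamma$ in frames adapted to the flag then lies in $B$. So at a general member, $\HH^1(C')$ maps onto the tangent space of $\Q$. Also $\HH^2(C')=0$, because the cokernel of $C'$ is torsion. Hence $\HH^1(C'')=0$, and the kernel $U$ of $C''$ has $H^1(U)=0$.

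Now $U$ is killed by $\ad\Phi$ in the quotient of $\End E$ by the endomorphisms preserving the filtration. This quotient is an iterated extension of semistable Higgs bundles of negative slope. If $U\ne0$, then $\chi(U)\le\pd U<0$ by Lemma \ref{RR}, which is impossible. So $U=0$. Generically $U$ is the image of $\mathfrak{so}(V,\gamma)$ in $\End V/A$, so this Lie algebra preserves the flag.

If the flag were trivial, $V^\vee$ would be the destabilizing subbundle, contrary to $\tau\ge0$. So $n=2$ and the flag is an isotropic line $N$, which forces $\Delta$ to be trivial. Apart from $V^\vee$, the proper non-zero invariant subbundles built from this flag are $(V/N)^\vee$, $N\oplus(V/N)^\vee$ and $N\oplus V^\vee$. If any of them has positive degree, then $\pd N>\tau/2$.
\end{proof}

\section{Connected Components of $\M(\alpha,\tau)$}

Let $\tau\ge0$. The semistable locus in a component of $\Q$ is open, hence connected or empty. By Corollary \ref{reduce} and Proposition \ref{raise}, we obtain a surjection
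\begin{equation}\label{map}
\left\{\begin{array}{c}\text{components of $\Q$ containing}\\ \text{a semistable point}\end{array}\right\}\sqcup
\left\{\begin{array}{c}\text{components of the set of}\\ \text{stable admissible chains}\end{array}\right\}
\longrightarrow\pi_0(\M).
\end{equation}
Two elements can have the same image only if both lie in the first set. If $\tau=\tau^+$ and the data are not exceptional, then \eqref{map} is bijective. Indeed, by Lemma \ref{MW}, forgetting $\beta$ then maps the whole stack of semistable triples to $\Q$. For $n=1$ and $\tau=\tau^+>0$ this gives $2^{2g}$ components.

\begin{thm}\label{thmA}
Assume {\rm(H)}. The moduli space $\M(\alpha,\tau)$ is non-empty if and only if $\tau^-\le\tau\le\tau^+$. It is connected if $\tau^-<\tau<\tau^+$ or $\tau=0$.
\end{thm}

\begin{proof}
By symmetry we may take $\tau\ge0$. The bound is Lemma \ref{MW}. If $\tau<\tau^+$, then the left side of \eqref{map} has exactly one element, by Propositions \ref{top} and \ref{exist} and Corollary \ref{reduce}. If $\tau=\tau^+$, the same propositions give non-emptiness, unless all components of $\Q$ are split. That requires $n=2$ and $g=0$, hence $\tau>0$, and is covered in the next proof.

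Let $\tau=0$. A semistable quadric bundle then has $V$ semistable, because $U\oplus V^\vee$ is invariant for every subbundle $U\subset V$. So it is joined to $(V,0)$ by scaling. Semistable parabolic bundles of a given type form an open part of a smooth connected stack, so $\M$ is connected.
\end{proof}

\begin{thm}\label{thmB}
Assume {\rm(H)}, $n=2$ and $\tau=\tau^+>0$. If there is a mixed point, then $\M(\alpha,\tau)$ has $2^{2g+q'}$ connected components. Otherwise it has
\[
(2^{2g}-1)2^{q'}\eta+2^{2g}p_0+\Big\lceil\frac12\sum_{e=1}^{R-1}p_e\Big\rceil
\]
connected components, or six fewer if the data are exceptional.
\end{thm}

\begin{proof}
\emph{The chains.} Let $u$ and $w$ be the weights of $E_1$ and $E_3$ at $x\in D$. Condition (A) says that $\theta_1=0$ off $D$, and that at $x\in D$
\[
\theta_1=\langle-u-w\rangle_x\qquad\text{and}\qquad\{\tilde w-\tilde u\}+\{-\tilde u-\tilde w\}<1 .
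\]
The inequality means that $|\tilde w|\ge|\tilde u|$ if $\tilde u>0$, and $|\tilde w|\le|\tilde u|$ if $\tilde u<0$. For the word $-+$ there is no solution. For $+-$ the weight $w$ can be either of the two. For $++$ and $--$ it must be the larger one. If there is a mixed point, there are thus no admissible chains, no split components and no exceptional data, and Proposition \ref{top} gives the count.

Assume now that no point is mixed. An admissible chain is the same as a line bundle $E_3$ with weights $w_x$, for one of the labellings $\sigma$, together with a non-zero section of $(E_3^2)_L$ up to scale. The degree $e\geq0$ of this sheaf is subject only to \eqref{parity}. The chains of type $(\sigma,e)$ form the pullback to $\mathrm{Sym}^eX$ of the squaring map of the Jacobian. This is connected if $e>0$, and consists of $2^{2g}$ points if $e=0$. As $d_1+d_3=\tau>0$, these chains are stable if and only if $d_3<\tau/2$.

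\emph{The split components.} Here $V'=N\oplus N'$ is a sum of isotropic lines, and $\deg N+\deg N'=2g-2+s_-$, where $s_-$ is the number of points with word $--$. A component is specified by $\deg N$ and by which of the two lines is the flag at each balanced point, up to exchanging $N$ and $N'$. At the other points a general flag differs from both lines. So for a general member, $V/N$ has weights $w_x$ and $V/N'$ has weights $w'_x$, for some labelling $\sigma$.

Let $e$ and $e'$ be the degrees of $((V/N)^2)_L$ and $((V/N')^2)_L$. With the representatives of \S\ref{cuts},
\[
e=2\deg N'+2g-2+s+\sum_x\big(2w_x-\langle2w_x\rangle_x\big),
\]
and likewise for $e'$. If $j_x=0$, the two terms at $x$ add up to $0$, $1$ or $-2$ for the words $++$, $+-$ and $--$ respectively. In general one adds $j_x$ at a weak point and subtracts it at a strong point. Hence $e+e'=R$.

The split components therefore correspond to the pairs $(\sigma,e)$ satisfying \eqref{parity}, modulo the involution which reverses the labelling and replaces $e$ by $R-e$. By (H) we have $e\ge2\pd(V/N)$ and $e'\ge2\pd(V/N')$. Also $\pd(V/N)+\pd(V/N')\ge\tau$. In particular $R>0$.

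If both quotients have degree at least $\tau/2$, then $e,e'>0$, the component has semistable points, and there are no stable chains of either type. Otherwise exactly one quotient, say $V/N$, has degree less than $\tau/2$. Then $e'>0$, the component has no semistable point, and the chains of type $(\sigma,e)$ are stable, while those of the opposite type are not. In both cases the orbit contributes $1$ to the left side of \eqref{map} if $0<e<R$, it contributes $2^{2g}$ if $e\in\{0,R\}$, and it contributes nothing otherwise.

The involution has at most one fixed point, so these contributions add up to the last two terms of the formula. Their sum is positive because $R>0$. The first term counts the non-split components.

\emph{Exceptional data.} Since $\tau>0$ we have $r=1$. The words are $++$ where $t_x=0$ and $--$ where $t_x=\frac12$, and $s_-$ is even. After a fixed twist, $W$ is an ordinary bundle on the torus. There are six non-split components, labelled by $(w_1,w_2)$ with $w_1\ne0$. There is also the split component with $\deg N=\deg N'$, where the isotropic lines generically have parabolic degree zero.

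Consider the semistable sums $V_v\oplus F_u$ of two quadric line bundles with $m=0$, where $F_u$ has weights $t_x$ and degree zero, and $u,v\in H^1(X;\Z_2)$ are the determinant data. Their invariants are $(u+v,uv)$, so they meet all seven components. Scaling the form on $F_u$ to zero and moving $F_u$ in the Jacobian shows that the component of $\M$ does not depend on $u$. It is also symmetric in $u$ and $v$. So the seven components have the same image in $\pi_0(\M)$.

In any other split component, every member has an isotropic line of parabolic degree at least $1$. This property passes to limits. By Lemma \ref{MW}, a semistable triple with $\det\gamma=0$ has $\gamma$ of rank one, and its only isotropic line $\ker\gamma$ has degree zero. So the semistable triples lying over such a split component form an open and closed set. There are thus no further identifications.
\end{proof}

\begin{thm}\label{thmC}
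Assume {\rm(H)}, $n\ge3$ and $\tau=\tau^+>0$. Then $\M(\alpha,\tau)$ has
\[
2^{2g+q'}\eta+2^{2g-1}\Big(\prod_{x\in D}(h^1_x+h_x^0)+\prod_{x\in D}(h^1_x-h_x^0)\Big)
\]
connected components, where the first summand is replaced by $1$ if the data are exceptional.
\end{thm}

\begin{proof}
By Propositions \ref{top} and \ref{exist}, the first set in \eqref{map} has $2^{2g+q'}\eta$ elements.

For an admissible chain, (A) with $p=1,2$ and the symmetry $\theta_i=\theta_{2n-i}$ give $\theta_i=\langle\theta_i\rangle_x$ for all $i$. So $\theta_i=0$ off $D$, and $\theta_i\le1-\rho_x$ on $D$. By \eqref{degs} the $d_i=-d_{2n+1-i}$ are non-increasing. They do not all vanish, since $\tau>0$. Thus every admissible chain is stable, by Proposition \ref{own}.

Choose a sequence $\lambda$ satisfying (A) at each point of $D$. A chain with these sequences is determined by the line bundle spanned by $E_n$ off $D$ and by the frames $f_n$ along $D$. The only condition is that its square be isomorphic to $K(\sum_{c_x=0}x)$. So there are $2^{2g}$ chains if the number of points with $c_x=0$ is even, and none otherwise. Summing over the choices gives the second summand.

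Suppose that the data are exceptional, and take $r$ as small as possible. No point is mixed or balanced, and $a_x>0$ exactly where $t_x=\frac12$. Consider sums $V_1\oplus F$ of semistable quadric bundles with $m=0$, where $F$ has rank $r$, weights $t_x$ and degree zero. Using for both summands the same end of the word as cut, the $V$-bundle $W$ is the sum of the corresponding $V$-bundles. As in the proof of Theorem \ref{thmA}, all choices of $F$ are joined to one another through semistable quadric bundles.

If $r=1$, the eight components of $\Q$ are labelled by $(w_1,w_2)$. By Proposition \ref{exist}, $V_1$ can have any invariants $(w_1,w_2)$ with $w_1\ne0$. So the components $(w_1+u,w_2+w_1u)$, for $u\in H^1(X;\Z_2)$, have the same image. Taking $u=w_1$ joins $(w_1,w_2)$ to $(0,w_2)$, and taking $w_1u\ne0$ changes $w_2$. Hence all eight are joined.

If $r=2$, then $n\ge4$ is even, and the four components of $\Q$ are labelled by $w_1$. Each of $V_1$ and $F$ can have any non-zero $w_1$. So for each $v\ne0$ the three components with $w_1\ne v$ have the same image. Hence all four are joined.
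\end{proof}

\begin{prop}\label{unique}
If $x$ is weak, or if $\alpha_i(x)+\alpha_j(x)\ne0$ in $\R/\Z$ for all $i,j$, then $h^0_x,h^1_x\le1$.
\end{prop}

\begin{proof}
In the second case the weak and the strong conditions coincide, so let $x$ be weak. We prove uniqueness by induction on $n\ge1$, for sequences satisfying (A) with all $\theta_i<1$.

Let $\varphi(t)$ and $\psi(t)$ count the points of $t+\Z$ in the intervals $I_i$ with $i$ odd and with $i$ even, respectively. Then $\varphi(\lambda_1)=\psi(\lambda_2)=0$, and $\varphi+\psi$ counts the points in $(\lambda_1,\lambda_{2n}]$. The jumps of $\varphi$ are prescribed by the weights and its minimum is $0$, so $\varphi$ does not depend on the sequence.

Let $\lambda'$ be another sequence with the same $c$, and suppose that $\lambda'_1<\lambda_1$. Then $\psi'>0$ on $(\lambda'_1,\lambda_1]$, so this interval does not contain $\lambda'_2$. Also $\lambda_1\notin(\lambda'_1,\lambda'_2]$, since $\varphi(\lambda_1)=0$. Hence $\lambda_2'=\lambda_1'$, and $\varphi+\psi'$ vanishes at $\lambda_1'$. So the weight $\lambda_1'$ has no representative in $(\lambda'_1,\lambda'_{2n}]$, although this interval contains all the $\lambda_i$. This is absurd, so $\lambda'_1=\lambda_1$. Now delete the first and last terms, exchange $V$ and $V^\vee$, and apply the induction hypothesis.
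\end{proof}

\begin{rem}
Let $n\ge4$ be even, and take generic weights with word $+-+-\dots+-$ at every point. Then $q=s$ and $\eta=2$. Listing the weights of $E$ increasingly in $(-\frac12,\frac12)$ or in $(0,1)$ shows that $h^0_x=h^1_x=1$. So $\M(\alpha,\tau^+)$ has $3\cdot2^{2g+s-1}$ components, none of which contains a maximal object. For $g\ge2$ and zero weights at strong points, Theorems \ref{thmB} and \ref{thmC} return the numbers $3\cdot2^{2g}+2g-4$ and $3\cdot2^{2g}$ of \cite{Got,GGM}.
\end{rem}

\section{The Case of Rational Weights}

Let $\Gamma$ be a cocompact Fuchsian group of signature $(g;m_1,\dots,m_s)$, with quotient $X$ and cone points $x_1,\dots,x_s$. A conjugacy class of elements of order dividing $m_i$ in $\Sp(2n,\R)$ is given by its eigenvalues in $\mathrm U(n)$, that is, by weights $\alpha_j(x_i)\in\frac1{m_i}\Z/\Z$. Fix such classes for the elliptic generators, and fix the Toledo invariant. The non-abelian Hodge correspondence \cite{BGM,GW} identifies the resulting part of the character variety homeomorphically with $\M(\alpha,\tau)$, where all points are strong. Since $\Sp(2n,\R)$ is connected, the character variety has the same components as the representation space \cite[Theorem 2.3]{GM}. We obtain the following.

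\begin{cor}\label{fuchs}
Let $g\ge1$. The space of representations $\Gamma\to\Sp(2n,\R)$ with elliptic classes $\alpha$ and Toledo invariant $\tau\in\sum\alpha_j(x_i)+\Z$ is non-empty if and only if $\tau^-\le\tau\le\tau^+$. It is connected unless $\tau$ is a non-zero endpoint of this interval. At such an endpoint it has $2^{2g}$ components if $n=1$, and the number given by Theorem \ref{thmB} or \ref{thmC} if $n\geq2$, applied to $-\alpha$ when $\tau<0$.
\end{cor}

\begin{rem}\label{compare}
Let $g\ge1$ and $n\ge3$, let all points be weak, and let all weights lie in $\{0,\frac12\}$, as in \cite[\S7]{KSZ2}. Then $a_x$ and $b_x$ are the multiplicities of $0$ and $\frac12$, and $\delta_x=0$. Maximal objects exist if and only if $\sum a_x$ is even. In the notation of Proposition \ref{unique} we have $\varphi=0$, so $\lambda_1=\lambda_2$ and $\lambda_{2n}-\lambda_1<1$. This difference is an integer, so the sequences satisfying (A) are constant. Adding the numbers of Theorem \ref{thmC} over all these weights gives
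\[
2^{2g}\Big(\Big\lceil\frac{(n+1)^s}2\Big\rceil+2^s\Big)
\]
maximal components. This differs from the number $(2^s+1)2^{2g+s-1}$ stated in \cite{KSZ2}. The total must grow with $n$, because the multiplicities $a_x$ are locally constant. The Stiefel-Whitney classes used there do not determine them.
\end{rem}

\begin{rem}\label{zero}
Some hypothesis is needed in genus zero. Take $s=3$, $n=1$ and $V=\mathcal O(-1)$, with weight $\frac38$ at each point. Then $\tau=\frac18$ and $(S^2V^\vee)_L\cong\mathcal O$, so a non-zero $\gamma$ gives a stable triple, although $\tau<\tau^-=\frac58$. What fails is Lemma \ref{RR}: the sheaves involved can be sums of copies of $\mathcal O(-1)$. This example is the simplest of the compact components found in \cite{DT,TT}.
\end{rem}

\end{document}
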